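\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cl}{\mathcal{C}}
\newcommand{\cm}{\operatorname{cm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Ex}{\mathbb{E}}

\title{The Smoothed Complexity of $k$-Means is Quadratic in $1/\sigma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-means method is fast in practice but exponential in the worst case. Arthur, Manthey, and R\"oglin proved that it needs $O(n^{34}k^{34}d^8\log^4(n)/\sigma^6)$ iterations in expectation when $n$ points in $[0,1]^d$ are perturbed by Gaussian noise of standard deviation $\sigma$.

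We improve this bound to $O(n^8k^2d^5\log(n)/\sigma^2)$, and we prove that the exponent of $\sigma$ is optimal: for every $\gamma>0$, there are instances with $O(\log(1/\sigma))$ points in constant dimension on which the method needs $\sigma^{-2+\gamma}$ iterations even after the perturbation.
\end{abstract}

\section{Introduction}

The $k$-means method, which goes back to Lloyd~\cite{Lloyd}, is a standard heuristic for clustering points in $\RR^d$. It usually stops after few iterations, although it can take $2^{\Omega(n)}$ iterations on $n$ points in the plane~\cite{Vattani}. Smoothed analysis~\cite{ST} addresses such discrepancies by adding a little random noise to an adversarial input before the running time is measured.

Arthur, Manthey, and R\"oglin~\cite{AMR} showed that the smoothed running time of $k$-means is polynomial. Their polynomial has a very high degree, and they asked for a small one. Their result also leaves open the question that smoothed analysis is meant to answer: how quickly does noise destroy the bad instances? In this paper, we reduce the exponents of all parameters and determine the exponent of the noise level exactly.

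\subsection{$k$-Means Method}

The input is a set $\X=\{x_1,\dots,x_n\}\subseteq\RR^d$ together with $k$ initial centers. An \emph{iteration} first assigns every point to its nearest center, which defines clusters $\cl_1,\dots,\cl_k$. It then moves the center of each $\cl_j$ to the center of mass $\cm(\cl_j)$. Empty clusters are discarded, and the method stops when nothing changes. The potential
\[
\Psi=\sum_j\sum_{x\in\cl_j}\|x-\cm(\cl_j)\|^2
\]
never increases. Counting Voronoi partitions shows that there are at most $n^{O(kd)}$ iterations~\cite{Inaba,Warren}; see \cite[Section~1.1]{AMR}.

\subsection{Related Work}

Arthur and Vassilvitskii gave the first superpolynomial worst-case lower bound~\cite{AVslow} and the first smoothed upper bound, $\poly(n^k,1/\sigma)$~\cite{AVicp}. Manthey and R\"oglin~\cite{MR} obtained the bounds $\poly(n^{\sqrt k},1/\sigma)$ and $k^{kd}\poly(n,1/\sigma)$, as well as a polynomial bound for $d=1$. For $d\ge2$, the best polynomial bound that we know of is that of~\cite{AMR}:
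\[
O\left(\frac{n^{34}k^{34}d^8\log^4 n}{\sigma^6}\right).
\]
More recently, Manthey and van Rhijn~\cite{MvR} proved a smoothed bound of $k^{12kd}\poly(n,k,d)/\sigma^4$ for the related Hartigan--Wong method.

\subsection{Our Contribution}

Let $T$ be the largest number of iterations that $k$-means performs on $\X$, over all choices of the initial centers. In particular, these centers may depend on the noise.

\begin{theorem}\label{thm:upper}
Let $d\ge2$, $2\le k\le n$, and $0<\sigma\le1$. Let $\X$ arise from $n$ arbitrary points in $[0,1]^d$ by adding independent $N(0,\sigma^2I_d)$ vectors. Then
\[
\Ex[T]=O\left(\frac{n^8k^2d^5\log n}{\sigma^2}\right).
\]
\end{theorem}

For $\sigma>1$, rescaling shows that the bound for $\sigma=1$ applies.

\begin{theorem}\label{thm:lower}
For every $\gamma>0$, there are constants $d$ and $K$ with the following property. For every sufficiently small $\sigma$, there are $n\le K\log(1/\sigma)$ points in $[0,1]^d$ and $k\le n$ fixed initial centers such that, with probability at least $1/2$, $k$-means performs at least $\sigma^{-2+\gamma}$ iterations on the perturbed points.
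\end{theorem}

Thus, a bound of the form $\Ex[T]\le\poly(n,k,d)/\sigma^\alpha$ holds if and only if $\alpha\ge2$. We do not claim that the exponents of $n$, $k$, and $d$ are optimal.

The upper bound uses three ideas from~\cite{AMR}: an iteration is recorded by its transition graph, the center of an unbalanced cluster is estimated from the points that it exchanges, and a spanning tree separates the points that fix the centers from those that are tested against bisectors. In~\cite{AMR}, the true centers are then replaced by the estimates, or by lattice points. This is expensive, because a small error in two nearby centers can tilt their bisector considerably.

In the main case, we keep the true centers and move the \emph{data points} until the estimates are exact. This shows that the input lies close to an algebraic set of large codimension, an event whose probability we bound without any lattice (Section~\ref{sec:other}). Graphs with few cycles are handled by a depth-first search (Section~\ref{sec:sparse}). Either way, we obtain one condition for every three points that switch clusters.

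The lower bound (Section~\ref{sec:lower}) is a hierarchy of gadgets in which each level repeatedly restarts the one below, as in Vattani's construction~\cite{Vattani}. We design it as a symmetric threshold network. Such networks are known to admit exponentially long runs~\cite{HL,GM}. The new feature is efficiency: each level multiplies the running time by $L$, but the diameter only by $O(\sqrt L)$.

\section{Preliminaries}

In Sections~2 to~4, we work under the hypotheses of Theorem~\ref{thm:upper}, and $C$ denotes an absolute constant whose value may change from line to line. If a probability is at most $b^e$ and $e\ge e'>0$, then it is also at most $b^{e'}$, because this is trivial for $b\ge1$. We use this to reduce exponents without further comment.

\begin{lemma}\label{lem:gauss}
Let $Y\sim N(\mu,\tau^2I_d)$ with $d\ge2$. The probability that $Y$ is within distance $t$ of
\begin{enumerate}
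\item[(a)] a fixed point is at most $\min\{(t/\tau)^2,(\sqrt{e/d}\cdot t/\tau)^d\}$;
\item[(b)] a fixed hyperplane is at most $t/\tau$;
\item[(c)] a fixed sphere is at most $2dt/\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) and the first bound in (a) follow by projecting to one and two dimensions, respectively. The second bound in (a) holds because the unit ball has volume at most $(2\pi e/d)^{d/2}$.

For (c), the density of $\|Y-p\|$ at $R$ is the integral of the density $f$ of $Y$ over the sphere of radius $R$ around $p$. The unit normal $\mathbf n$ of the sphere satisfies $\sum_i|\mathbf n_i|\ge1$. A line parallel to the $i$th axis meets the sphere at most twice, so the integral of $f|\mathbf n_i|$ is at most $2/(\sqrt{2\pi}\tau)$. Hence, $\|Y-p\|$ has density at most $d/\tau$.
\end{proof}

\subsection{Potential Drop in an Iteration of $k$-Means}

Almost surely, disjoint nonempty subsets of $\X$ have different centers of mass, and no data point is equidistant from two such centers. So from the third iteration on, any two of the clusters with which an iteration starts are separated by a hyperplane. We call an iteration \emph{regular} if it is not one of the first two and some point switches clusters in it. At most three iterations of a run are not regular.

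Consider a regular iteration that turns clusters $\cl_j$ with centers $c_j=\cm(\cl_j)$ into clusters $\cl_j'$. Let $g_j=\sum_{x\in\cl'_j}(x-c_j)$. If $x$ switches from $\cl_i$ to $\cl_j$, let $H_x$ be the bisector of $c_i$ and $c_j$, and let $\delta_x=\|c_i-c_j\|$.

\begin{lemma}\label{lem:drop}
If the potential drops by at most $\eps$, then
\[
\sum_j\|g_j\|\le\sqrt{n\eps}\qquad\text{and}\qquad\sum_{x\text{ switches}}2\delta_x\dist(x,H_x)\le\eps.
\]
\end{lemma}

\begin{proof}
Reassigning $x$ gains $\|x-c_i\|^2-\|x-c_j\|^2=2\delta_x\dist(x,H_x)$. Recomputing the center of a nonempty $\cl_j'$ gains $\|g_j\|^2/|\cl'_j|$, and $g_j=0$ if $\cl_j'$ is empty. The first claim follows from Cauchy--Schwarz and $\sum_j|\cl_j'|=n$.
\end{proof}

\subsection{The Distance between Centers}

\begin{definition}
Let $\delta$ be the minimum of $\|\cm(A)-\cm(B)\|$ over all disjoint nonempty $A,B\subseteq\X$ that are separated by a hyperplane or satisfy $|A|+|B|\le2d$.
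\end{definition}

The next proof uses the idea of Arthur and Vassilvitskii~\cite{AVicp} of replacing an arbitrary hyperplane by one through data points.

\begin{lemma}\label{lem:delta}
For all $t>0$, we have $\Pr[\delta\le t]\le(Cn^2t/\sigma)^d$.
\end{lemma}

\begin{proof}
There are at most $(3n)^{2d}$ pairs with $|A|+|B|\le2d$. For each of them, $\cm(A)-\cm(B)$ is Gaussian with standard deviation at least $\sigma/\sqrt d$. By Lemma~\ref{lem:gauss}(a), these pairs contribute at most $(9\sqrt e\,n^2t/\sigma)^d$.

Now suppose that $|A|+|B|>2d$, that $H$ separates $A$ from $B$, and that $\|\cm(A)-\cm(B)\|\le t$. The average distance from $H$ of the points in $A$ is $\dist(\cm(A),H)\le t$, and likewise for $B$. So there are $2d$ data points whose distances from $H$ sum to at most $2dt$.

Project these points onto $H$. Among the projections, choose the vertices of a simplex of maximum volume in their affine hull. There are at most $d$ vertices. By maximality, every projection is an affine combination of them with coefficients in $[-1,1]$. Applying the same combinations to the original points, we find $d$ data points whose affine hull is within distance $2dt$ of each of the other $d$ points. By Lemma~\ref{lem:gauss}(b), such points exist with probability at most
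\[
\binom nd^2\left(\frac{2dt}\sigma\right)^d\le\left(\frac{Cn^2t}\sigma\right)^d.\qedhere
\]
\end{proof}

\subsection{The Distance to an Algebraic Set}

Neighborhoods of real algebraic sets have been bounded in terms of degree and codimension by Wongkew~\cite{Wongkew}, Lotz~\cite{Lotz}, and Basu and Lerario~\cite{BL}. We need a version for projections of such sets, without a loss that is exponential in the ambient dimension. The $\ell_1$-norm allows a short proof.

\begin{lemma}\label{lem:tube}
Let $F\colon\RR^N\times\RR^P\to\RR^Q$ be a polynomial map of degree at most $3$ whose derivative has rank $Q$ at every point of $M=F^{-1}(0)$. Let $q=Q-P\ge1$, $\rho>0$, and $X\sim N(\mu,\sigma^2I_N)$. Then
\[
\Pr\bigl[\exists(z,p)\in M\colon\|z-X\|_1\le\rho\bigr]\le3^{P+Q}\left(\frac{CN\rho}{q^2\sigma}\right)^q.
\]
\end{lemma}

\begin{proof}
Fix $\tau>0$, and let $E_\tau$ be the event that some $(z,p)\in M$ satisfies both $\|z-X\|_1\le\rho$ and $\tau(\|p\|+\sqrt P)^2\le\rho$. As $\tau\to0$, these events increase to the event in the lemma. So it suffices to bound $\Pr[E_\tau]$.

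For $\omega\in(1,2)^N$ and $w\in(0,1)^P$, to be chosen below, the function
\[
\sum_i\omega_i|z_i-X_i|+\tau\|p-w\|^2
\]
tends to infinity with $\|(z,p)\|$. If $E_\tau$ occurs, then it has a minimizer $(z^*,p^*)$ on $M$, and $\|z^*-X\|_1\le3\rho$. Let $I=\{i:z_i^*\ne X_i\}$, let $s_i$ be the sign of $z_i^*-X_i$ for $i\in I$, and let $y$ be the restriction of $X$ to the complement $I^c$. Then $(z_I^*,p^*)$ is a local minimizer of
\[
\varphi(z_I,p)=\sum_{i\in I}s_i\omega_iz_i+\tau\|p-w\|^2\qquad\text{subject to}\qquad F_y(z_I,p):=F(z_I,y,p)=0.
\]

Now fix $I$ and $s$. Apply Sard's theorem to the projection of the manifold $M$ onto the coordinates in $I^c$. It shows that, for almost every $y$, the derivative $DF_y$ has rank $Q$ at all zeros of $F_y$. For such $y$, there are no zeros unless $|I|\ge q$, and every local minimizer extends to a solution $(z_I,p,\lambda)$ of
\begin{equation}\label{eq:lagrange}
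F_y=0,\qquad\nabla\varphi-(DF_y)^{\mathsf T}\lambda=0.
\end{equation}
This is a system of $|I|+P+Q$ equations of degree at most $3$ in as many unknowns. Its first block has rank $Q$ and does not involve $(\omega_I,w)$. The derivative of its second block with respect to $(\omega_I,w)$ is invertible. By the parametric form of Sard's theorem, all real solutions of~\eqref{eq:lagrange} are therefore nondegenerate for almost every $(\omega,w)$. In this case, B\'ezout's theorem bounds their number by $3^{|I|+P+Q}$. By Fubini's theorem, we can fix one pair $(\omega,w)$ for which this holds for all $I$ and $s$ and almost every $y$.

The solutions of~\eqref{eq:lagrange} depend on $X$ only through $y$, which is independent of $X_I$. Given $s$ and a solution, $X_I$ has to lie in a fixed simplex of volume $(3\rho)^{|I|}/|I|!$. Hence,
\[
\Pr[E_\tau]\le\sum_{i=q}^N\binom Ni2^i\,3^{i+P+Q}\frac{(3\rho)^i}{i!\,\sigma^i}\le3^{P+Q}\sum_{i\ge q}\left(\frac{18e^2N\rho}{q^2\sigma}\right)^i.
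\]
If the last base is at most $1/2$, we sum the geometric series. Otherwise, the lemma is trivial for large enough $C$.
\end{proof}

\section{Transition Blueprints}

The \emph{transition graph}~\cite{AMR} of an iteration has a vertex for each cluster. For each point $x_e$ that switches from $\cl_i$ to $\cl_j$, it has an edge from $i$ to $j$ labeled with the index $e$. Unlike those in~\cite{AMR}, our blueprints carry no information about positions.

\begin{definition}
A \emph{blueprint} is a weakly connected, loopless, directed multigraph with $m\ge1$ edges and $\nu\le k$ vertices, whose edges have distinct labels from $\{1,\dots,n\}$. Blueprints that differ only in the names of their vertices are identified.
\end{definition}

Degrees, neighbors, and spanning trees refer to the underlying undirected multigraph. We write $\beta=m-\nu+1$ for the number of edges outside a spanning tree. Let $b_j$ be the in-degree minus the out-degree of the vertex $j$, and call $j$ \emph{balanced} if $b_j=0$. For a family $z=(z_e)$ of points in $\RR^d$ indexed by the edges, let
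\[
S_j(z)=\sum_{e\text{ enters }j}z_e-\sum_{e\text{ leaves }j}z_e.
\]
We write $x=(x_e)$ for the family of data points. Since $\sum_{y\in\cl_j}(y-c_j)=0$, every vertex of a component of a transition graph satisfies
\begin{equation}\label{eq:g}
g_j=S_j(x)-b_jc_j.
\end{equation}

\begin{definition}
A blueprint is \emph{$\eta$-tight} if there are points $c_j\in\RR^d$, distinct for adjacent vertices, such that
\[
\sum_j\|S_j(x)-b_jc_j\|\le\eta\qquad\text{and}\qquad\sum_e\dist(x_e,H_e)\le\eta,
\]
where $H_e$ is the bisector of the points assigned to the ends of $e$. A blueprint is \emph{admissible} if every balanced vertex has degree at least $2d+2$ and every unbalanced vertex has at least two distinct neighbors.
\end{definition}

Admissibility is a combinatorial property. Tightness is an event that depends only on the $m$ data points named in the blueprint.

\begin{lemma}\label{lem:tight}
Let $\eta=\sqrt{n\eps}$ and suppose that $\delta>4\eta$. If a regular iteration decreases the potential by at most $\eps$, then every component of its transition graph that contains an edge is an admissible, $\eta$-tight blueprint.
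\end{lemma}

\begin{proof}
Tightness follows from Lemma~\ref{lem:drop} and~\eqref{eq:g}, because $\eps/(2\delta)\le\eta$.

Suppose that a balanced vertex $j$ has degree at most $2d$. The sets $A$ and $B$ of points that enter and leave it satisfy $\|\cm(A)-\cm(B)\|=\|g_j\|/|A|\le\eta$, which contradicts $\delta>4\eta$. Balanced vertices have even degree, so this degree is at least $2d+2$.

Suppose that an unbalanced vertex $j$ has only one neighbor $i$, and let $u$ be the unit vector in direction $c_i-c_j$. For every edge $e$ at $j$, the number $(x_e-c_j)\cdot u$ differs from $\|c_i-c_j\|/2$ by $\dist(x_e,H_e)$. Summing with the signs in $S_j$ yields
\[
|b_j|\cdot\|c_i-c_j\|/2\le\|g_j\|+\eta\le2\eta.
\]
Hence $\delta\le\|c_i-c_j\|\le4\eta$, again a contradiction.
\end{proof}

In every admissible blueprint $G$, we fix a vertex $r$ of minimum degree as the \emph{root} and denote its degree by $a$. Then $a\ge2$ and $m\ge a\nu/2\ge\nu$. We call $G$ \emph{sparse} if $a=2$ and $\beta<m/3$. The \emph{order} of $G$ is
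\[
q=\begin{cases}
m-2\beta&\text{if $G$ is sparse,}\\
\beta-a+2&\text{if $G$ is not sparse and $r$ is unbalanced,}\\
\beta-d&\text{if $r$ is balanced.}
\end{cases}
\]
The order will be the number of conditions that tightness imposes on the data.

\begin{lemma}\label{lem:order}
Every admissible blueprint satisfies $q\ge m/3$, $q\ge2$, and $q\ge\beta-a$.
\end{lemma}

\begin{proof}
We first show $q\ge m/3$. If $a=2$, then $r$ is unbalanced, and the claim is immediate from the definition of sparseness. If $a\ge3$ and $r$ is unbalanced, then $\nu\ge3$. From $(a-3)(\nu-3)\ge0$, we get
\[
2m/3\ge a\nu/3\ge a+\nu-3=m-q.
\]
If $r$ is balanced, then $a\ge2d+2$ and $\nu\ge2$. Hence,
\[
2m/3-\nu\ge\nu(a-3)/3\ge(4d-2)/3\ge d,
\]
which gives $q=m-\nu+1-d>m/3$.

For $q\ge2$, it now suffices to show $m\ge4$. This is clear if there is a balanced vertex. Otherwise $\nu\ge3$, and $m\le3$ is possible only for a triangle. But every orientation of a triangle has a balanced vertex.

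Finally, $q\ge\beta-a$ holds in each of the three cases, since $m-2\beta>\beta$ in the first and $d\le a$ in the third.
\end{proof}

\begin{lemma}\label{lem:count}
There are at most $(Cn^3\min\{k,3q\})^q$ admissible blueprints of order $q$.
\end{lemma}

\begin{proof}
Fix $m$ and $\nu$. Every vertex is the head or the tail of a labeled edge, so the $\nu!$ renamings of the vertices of a blueprint are all different. As $\nu\le m$, the number of blueprints is at most
\[
\binom nm\frac{\nu^{2m}}{\nu!}\le\left(\frac{en}m\right)^m\nu^{2m}\left(\frac e\nu\right)^\nu\le e^{2m}n^m\nu^{m-\nu}.
\]
If one of them is admissible and has order $q$, then Lemma~\ref{lem:order} gives $m\le3q$ and $m-\nu\le q+a\le q+2m/\nu$. Since $\nu^{2m/\nu}\le4^m$, the count is at most $(Cn^3\nu)^q$. Moreover, $\nu\le\min\{k,3q\}$, and there are at most $9q^2$ choices for $m$ and $\nu$.
\end{proof}

\section{Analysis of Transition Blueprints}

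We show that an admissible blueprint of order $q$ is $\eta$-tight with probability at most $(Cd^{3/2}\eta/\sigma)^q$. Whenever a blueprint is tight, $c_j$ denotes points that witness this, and $g_j$ is defined by~\eqref{eq:g}.

\subsection{Sparse Blueprints}\label{sec:sparse}

\begin{lemma}\label{lem:sparse}
A sparse blueprint of order $q$ is $\eta$-tight with probability at most $(Cd\eta/\sigma)^q$.
\end{lemma}

\begin{proof}
We may assume that $d\eta\le\sigma$. Take a depth-first search tree rooted at $r$. For $j\ne r$, let $f_j$ be the edge between $j$ and its parent. We first reveal the points of all non-tree edges. Then we reveal the points $x_{f_j}$ one by one, children before parents. When it is the turn of $j$, the points of all other edges at $j$ are known. So $S_j(x)$ is conditionally Gaussian with standard deviation $\sigma$. In two situations, tightness restricts $S_j(x)$ to a set that is already determined at this time.

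If $j$ is balanced, then tightness requires $\|S_j(x)\|\le\eta$. This has conditional probability at most $(\eta/\sigma)^2$. We give $j$ two credits.

Suppose instead that $j$ is unbalanced and has an unbalanced child $i$. Let $e=f_i$, $\hat c_i=S_i(x)/b_i$, and $\hat c_j=S_j(x)/b_j$. Tightness implies $\|\hat c_i-c_i\|+\|\hat c_j-c_j\|\le\eta$. It also implies that $\|x_e-c_i\|$ and $\|x_e-c_j\|$ differ by at most $2\dist(x_e,H_e)\le2\eta$. Therefore,
\[
\bigl|\,\|x_e-\hat c_j\|-\|x_e-\hat c_i\|\,\bigr|\le3\eta.
\]
Both $x_e$ and $\hat c_i$ are known, so $\hat c_j$ has to lie within distance $3\eta$ of a known sphere. By Lemma~\ref{lem:gauss}(c), this has conditional probability at most $6d|b_j|\eta/\sigma$. We give $j$ one credit.

The product of the nonzero $|b_j|$ is at most $\prod_j2^{\deg j}=4^m$. So if $q'$ credits are given in total, the blueprint is tight with probability at most $C^m(d\eta/\sigma)^{q'}$. As $m\le3q$, it remains to show that $q'\ge q$.

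A non-root vertex that has a child but no credit has a balanced child, which can pass on one of its two credits. Hence $q'\ge\nu-1-\ell$, where $\ell$ is the number of leaves other than the root. Every such leaf is incident to a non-tree edge, since $a=2$. In a depth-first search tree, no edge joins two such leaves. Thus $\ell\le\beta$, and $q'\ge\nu-1-\beta=m-2\beta=q$.
\end{proof}

\subsection{Other Blueprints}\label{sec:other}

\begin{lemma}\label{lem:other}
An admissible blueprint of order $q$ that is not sparse is $\eta$-tight with probability at most $(Cd^{3/2}\eta/\sigma)^q$.
\end{lemma}

\begin{proof}
We begin by choosing a spanning tree and a set of \emph{test edges}. If $r$ is balanced, we take any spanning tree, and all $\beta$ non-tree edges are test edges. If $r$ is unbalanced, we take a spanning tree that contains edges from $r$ to two distinct neighbors. Then at most $a-2$ non-tree edges are incident to $r$, and we choose $\beta-a+2$ test edges among the other non-tree edges.

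\medskip\noindent\emph{The algebraic set.}
We use variables $z_e\in\RR^d$ for all edges, parameters $p_j\in\RR^d$ for all balanced vertices, and parameters $u_e\in\RR$ for all test edges. Let $\hat c_j=p_j$ if $j$ is balanced, and let $\hat c_j=S_j(z)/b_j$ if $j\ne r$ is unbalanced. This defines $\hat c_j$ at both ends of every test edge. Let $M$ be the solution set of
\begin{align}
S_j(z)&=0&&\text{for every balanced }j\ne r,\label{eq:M1}\\
\|z_e-\hat c_i\|^2-\|z_e-\hat c_j\|^2&=0&&\text{for every test edge }e=(i,j),\label{eq:M2}\\
u_e\|\hat c_i-\hat c_j\|^2-1&=0&&\text{for every test edge }e=(i,j).\label{eq:M3}
\end{align}
These equations have degree at most $3$. Let $Q$ be the number of scalar equations and $P$ the number of scalar parameters. Then $Q-P$ is the number of test edges, reduced by $d$ if $r$ is balanced. So $Q-P=q$. By admissibility, there are at most $m/d$ balanced vertices, and hence $P+Q\le5m$.

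We check that the equations have independent gradients on $M$. The sums $S_j(z)$ for $j\ne r$, together with the points $z_e$ of the non-tree edges, form a linear coordinate system on $\RR^{md}$, because the points of the tree edges can be recovered from them, starting at the leaves. In these coordinates, the following holds.
\begin{itemize}
\item The left-hand sides of~\eqref{eq:M1} are coordinates.
\item The point $z_e$ of a test edge occurs only in its own equation~\eqref{eq:M2}. The derivative is $2(\hat c_j-\hat c_i)$, which is nonzero by~\eqref{eq:M3}.
\item The parameter $u_e$ occurs only in its own equation~\eqref{eq:M3}, again with nonzero derivative.
\end{itemize}
So the rank is $Q$.

\medskip\noindent\emph{Moving the data points.}
Suppose that the blueprint is $\eta$-tight. We construct a point $z=x+y$ near $x$. For a test edge $e$, let $z_e$ be the orthogonal projection of $x_e$ onto $H_e$. For any other non-tree edge, let $z_e=x_e$. The displacements $\|y_e\|$ of the non-tree edges sum to at most $\eta$. Then choose the points of the tree edges such that
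\[
S_j(z)=b_jc_j,\quad\text{or equivalently}\quad S_j(y)=-g_j,\qquad\text{for all }j\ne r.
\]
Let $f$ be a tree edge, and sum the equations $S_j(y)=-g_j$ over the subtree below $f$. Edges within the subtree cancel. This expresses $\pm y_f$ as a signed sum of distinct vectors $g_j$ and of displacements of distinct non-tree edges. Hence $\|y_f\|\le2\eta$, and
\[
\|z-x\|_1\le\sqrt d\,\bigl(2(\nu-1)\eta+\eta\bigr)\le2\sqrt d\,m\eta.
\]
Set $p_j=c_j$ and $u_e=\|c_i-c_j\|^{-2}$. Then $\hat c_j=c_j$ wherever $\hat c_j$ is defined, so~\eqref{eq:M1} to~\eqref{eq:M3} hold exactly.

We can now apply Lemma~\ref{lem:tube} with $N=md$ and $\rho=2\sqrt d\,m\eta$. Since $m\le3q$, we have $N\rho/q^2\le18d^{3/2}\eta$ and $3^{P+Q}\le3^{15q}$. The lemma follows.
\end{proof}

\subsection{The Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\Delta$ be the smallest potential drop in any regular iteration of any run on $\X$, with $\Delta=\infty$ if there is no such iteration. Let $\eps>0$ and $\eta=\sqrt{n\eps}$. By Lemma~\ref{lem:tight}, $\Delta\le\eps$ implies that $\delta\le4\eta$ or that some admissible blueprint is $\eta$-tight. Lemmas~\ref{lem:delta}, \ref{lem:order}, \ref{lem:count}, \ref{lem:sparse}, and~\ref{lem:other} yield
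\[
\Pr[\Delta\le\eps]\le\left(\frac{Cn^2\eta}\sigma\right)^2+\sum_{q\ge2}\left(\frac{Cn^3\min\{k,3q\}d^{3/2}\eta}\sigma\right)^q.
\]
We separate the term $q=2$. The remaining terms are bounded by a geometric series. If its ratio exceeds $1/2$, the following bound is trivial, so in all cases
\begin{equation}\label{eq:tail}
\Pr[\Delta\le\eps]\le\frac{Cn^7d^3\eps}{\sigma^2}+\left(\frac{Cn^7k^2d^3\eps}{\sigma^2}\right)^{3/2}.
\end{equation}

Choose $\Lambda=O(kd\log n)$ such that the worst-case bound reads $T\le e^\Lambda$. After the first iteration, the potential is at most the sum of the squared distances of the points from the center of the unit cube. This sum is at most $nd/2+2Z$, where $Z$ is a $\chi^2$ variable with $nd$ degrees of freedom. Since $\Ex[e^{Z/4}]=2^{nd/2}$, we have $\Pr[Z\ge2nd+4\Lambda]\le e^{-\Lambda}$. So the potential exceeds $\Psi^*=5nd+8\Lambda$ only on an event that contributes at most $1$ to $\Ex[T]$. Outside this event, $T\le3+\Psi^*/\Delta$.

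Let $A=Cn^7d^3\Psi^*/\sigma^2$ and $B=k^2A$. By~\eqref{eq:tail},
\[
\Ex[T]\le4+\int_0^{e^\Lambda}\min\left\{1,\frac At+\left(\frac Bt\right)^{3/2}\right\}dt\le5+A\Lambda+3B.
\]
As $\Psi^*=O(nd+kd\log n)$ and $k\le n$, both $A\Lambda$ and $B$ are $O(n^8k^2d^5\log(n)/\sigma^2)$.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

Fix an odd integer $L\ge3$, and let $\lambda=420L$ and $r_\ell=\lambda^{\ell/2}$. For every $h\ge1$, we construct an instance of diameter $O(r_h)$ that needs $L^h$ iterations and tolerates perturbations of constant size. In this section, constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $L$, but never on $h$.

\subsection{A Threshold Network}

The network has levels $\ell=1,\dots,h$. Level $\ell$ consists of \emph{spins} $s_{\ell,1},\dots,s_{\ell,2L}\in\{-1,1\}$. With $\theta_i=(-1)^{\lceil i/2\rceil-1}$, let
\[
o_\ell=\sum_{i\text{ odd}}\theta_is_{\ell,i}\qquad\text{and}\qquad a_\ell=\sum_{i\text{ even}}\theta_is_{\ell,i}.
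\]
We also set $o_{h+1}=1$ and $a_{h+1}=-1$. Informally, the spins of level $\ell$ adopt the value $o_{\ell+1}$ one after another. Each odd spin reverses $o_\ell$ and thereby restarts the level below. The following even spin waits until that level has finished.

Take three mutually orthogonal spaces of dimension $4L+1$, and let $U_\ell$ be the one with index $\ell\bmod3$. Let $e_{\ell,1},\dots,e_{\ell,2L},f_{\ell,0},\dots,f_{\ell,2L}$ be an orthonormal basis of $U_\ell$. Define $\alpha_{\ell,i}\ge1$ by
\[
\alpha_{\ell,i}^2=\begin{cases}
1&\text{if }i=1,\\
2&\text{if $i>1$ is odd,}\\
3&\text{if $i<2L$ is even,}\\
31/8&\text{if }i=2L,
\end{cases}
\]
except that on level $1$ the values for even $i$ are reduced by $1/2$. Let $w_\ell=\sum_i(10/\alpha_{\ell,i})e_{\ell,i}$, so that $\|w_\ell\|^2\le200L$. The spin $s_{\ell,i}$ is assigned the vector
\[
v_{\ell,i}=r_\ell\,(\alpha_{\ell,i}e_{\ell,i}+f_{\ell,i-1}+f_{\ell,i})-r_{\ell-1}\theta_i\cdot\begin{cases}w_{\ell-1}&\text{if $i$ is odd,}\\f_{\ell-1,2L}/4&\text{if $i$ is even,}\end{cases}
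\]
where the second term is omitted for $\ell=1$. Let $Z_\ell=\sum_is_{\ell,i}v_{\ell,i}$ for $1\le\ell\le h$. Let $Z_0=0$, and let $Z_{h+1}$ be the constant vector $-r_h(w_h-f_{h,2L}/4)$. In one \emph{step}, every spin is simultaneously replaced by the sign of its \emph{field}
\[
\phi_{\ell,i}=v_{\ell,i}\cdot(2Z_\ell-Z_{\ell+1}-Z_{\ell-1}).
\]

\begin{lemma}\label{lem:network}
Started with all spins equal to $-1$, the network changes its state in each of the first $L^h$ steps. In every state that it reaches, all fields satisfy $|\phi_{\ell,i}|\ge r_\ell^2/(8\lambda)$.
\end{lemma}

\begin{proof}
We split the inner product into its parts in $U_\ell$ and $U_{\ell-1}$. This gives $\phi_{\ell,i}=r_\ell^2\phi'+r_{\ell-1}^2\phi''$, where, with $s_{\ell,0}=s_{\ell,2L+1}=0$,
\begin{align*}
\phi'&=(2\alpha_{\ell,i}^2+4)s_{\ell,i}+2s_{\ell,i-1}+2s_{\ell,i+1}+10\,o_{\ell+1}+\tfrac14a_{\ell+1}\mathbf 1_{i=2L},\\
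\phi''&=\theta_i\cdot\begin{cases}2\|w_{\ell-1}\|^2o_\ell+10\sum_{i'}s_{\ell-1,i'}&\text{if $i$ is odd,}\\a_\ell/8+s_{\ell-1,2L}/4&\text{if $i$ is even.}\end{cases}
\end{align*}
On level $1$, we have $\phi''=0$.

Define a procedure $\mathrm{Sweep}(\ell)$ as follows: for $j=1,\dots,L$, flip $s_{\ell,2j-1}$, call $\mathrm{Sweep}(\ell-1)$, and flip $s_{\ell,2j}$. The call $\mathrm{Sweep}(0)$ does nothing. Then $\mathrm{Sweep}(h)$ performs at least $L^h$ flips. We show that the network performs exactly these flips, one per step.

Call a spin of level $\ell$ \emph{aligned} if it equals $o=o_{\ell+1}$, and call a level \emph{active} if it has a spin that is not aligned. Since $L$ is odd, a level whose spins all equal $s$ has $o_\ell=a_\ell=s$. So initially, only level $h$ is active. If exactly the first $j$ odd spins of level $\ell$ are aligned, then $o_\ell=(-1)^{j-1}o$. The same holds for the even spins and $a_\ell$. In particular, each flip of an odd spin reverses $o_\ell$. By induction along the procedure, every state of $\mathrm{Sweep}(h)$ has the following properties.
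\begin{itemize}
\item All $o_\ell$ and $a_\ell$ are $\pm1$, and the aligned spins of each level form an initial segment.
\item If $\ell$ is active, then $a_{\ell+1}=-o_{\ell+1}$. If also $\ell<h$, then level $\ell+1$ is active and its first non-aligned spin is even.
\item The next spin to be flipped is the first non-aligned spin of the lowest active level.
\end{itemize}
In such a state, $|\phi''|\le420L=\lambda$, so $\phi''$ contributes at most $r_\ell^2$ to the field in absolute value. The values of $o\phi'$ are as follows, where those in parentheses apply to level $1$.
\begin{center}
\begin{tabular}{l|cc}
&$i$ odd&$i$ even\\\hline
aligned spin&$\ge12$&$\ge12$\\
first non-aligned spin&$2$&$0\ \ (1)$\\
any later spin&$-2$&$-4\ \ (-3)$
\end{tabular}
\end{center}
So aligned spins and later spins keep their values. The first non-aligned spin flips if it is odd or on level $1$, and then its level is the lowest active one. In all these cases, $|\phi_{\ell,i}|\ge r_\ell^2$.

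It remains to consider a first non-aligned spin with $i=2j$ on a level $\ell\ge2$. Here $\phi'=0$, $o_\ell=o\theta_i$, and $a_\ell=-o_\ell$. Therefore,
\[
o\phi''=-\tfrac18+\tfrac14\,o_\ell\,s_{\ell-1,2L}.
\]
This is $-3/8$ while level $\ell-1$ is active, and it is $1/8$ otherwise. So the spin flips exactly when the procedure prescribes it, and $|\phi_{\ell,i}|\ge r_{\ell-1}^2/8$.
\end{proof}

\subsection{Simulation by $k$-Means}

\begin{lemma}\label{lem:embed}
There is a constant $\xi>0$, depending only on $L$, with the following property. For every $h$, there are $O(h)$ points in $\RR^{12L+4}$, of diameter $O(r_h)$, and $h+1$ initial centers such that $k$-means performs at least $L^h$ iterations, even if every point is displaced by an arbitrary vector of length less than $\xi$.
\end{lemma}

\begin{proof}
Let $e_0$ be a unit vector orthogonal to all $U_\ell$. We will first choose a small $\kappa\in(0,1)$ and then a large integer $W$, both depending only on $L$. Until they are fixed, hidden constants do not depend on them.

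Let $A_0=0$ and $A_\ell=A_{\ell-1}+2\kappa r_\ell$. For $j=0,\dots,h$, we place $W$ \emph{anchor points} at $A_je_0$. Let $Y_\ell=\sum_iv_{\ell,i}$ for $1\le\ell\le h$, and let $Y_0=0$ and $Y_{h+1}=Z_{h+1}$. Each spin is represented by the point
\[
x_{\ell,i}=(A_\ell-\kappa r_\ell+t_{\ell,i})e_0+v_{\ell,i},\qquad\text{where}\qquad t_{\ell,i}=-\frac{v_{\ell,i}\cdot(Y_{\ell+1}-Y_{\ell-1})}{4\kappa r_\ell W}.
\]
For large $W$, we have $|t_{\ell,i}|\le\kappa r_\ell/2$. A state of the network corresponds to the following clustering. The anchor points at $A_je_0$ belong to $\cl_j$. The point $x_{\ell,i}$ belongs to $\cl_\ell$ if $s_{\ell,i}=1$, and to $\cl_{\ell-1}$ otherwise.

The vectors $v_{\ell,i}$ of the spins in $\cl_j$ sum to $V_j=(Y_j+Z_j+Y_{j+1}-Z_{j+1})/2$. Since $|\cl_j|=W+O(1)$, the center of $\cl_j$ is $c_j=A_je_0+\zeta_j$, where
\[
\zeta_j=\frac{V_j}W+O\left(\frac{\kappa r_j}W\right)e_0+O\left(\frac{r_j}{W^2}\right).
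\]
For $x=x_{\ell,i}$, we obtain
\begin{align*}
\|x-c_{\ell-1}\|^2-\|x-c_\ell\|^2
&=4\kappa r_\ell t_{\ell,i}+\frac2W\,v_{\ell,i}\cdot(V_\ell-V_{\ell-1})+O\left(\frac{\kappa^2r_\ell^2}W+\frac{r_\ell^2}{W^2}\right)\\
&=\frac1W\Bigl(\phi_{\ell,i}+O\bigl(\kappa^2+1/W\bigr)r_\ell^2\Bigr).
\end{align*}
For small $\kappa$ and large $W$, the error term inside the parentheses is at most $r_\ell^2/(16\lambda)$ in absolute value. By Lemma~\ref{lem:network}, in every state that the network reaches, $x$ therefore prefers $c_\ell$ to $c_{\ell-1}$ if and only if $\phi_{\ell,i}>0$. Both distances are $O(r_\ell)$, so they differ by $\Omega(r_\ell/W)$.

Next, we rule out all other centers. If $x=x_{\ell,i}$ and $j\notin\{\ell-1,\ell\}$, let $j'$ be the one of $\ell-1$ and $\ell$ that is nearer to $j$. If $x$ is an anchor point at $A_{j'}e_0$, let $j$ be any other index. In both cases, put $R=r_{\max\{j,j'\}}$. Along the axis $e_0$, the value $A_{j'}$ lies between $x$ and $A_j$, and $|A_j-A_{j'}|\ge2\kappa R$. Thus,
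\[
\|x-A_je_0\|^2-\|x-A_{j'}e_0\|^2\ge4\kappa^2R^2.
\]
Both distances are $O(R)$, so they differ by $\Omega(\kappa^2R)$. On the other hand, $\|\zeta_j\|+\|\zeta_{j'}\|=O(R/W)$. For large $W$, the center $c_{j'}$ is therefore closer to $x$ than $c_j$ by $\Omega(\kappa^2R)$.

Now fix $\kappa$ and $W$, and start from the centers of the clustering in which all spins are $-1$. We have shown that each iteration of $k$-means performs one step of the network. Moreover, there is a constant $\xi>0$ such that, throughout the run, every point is closer to its nearest center than to any other center by at least $4\xi$. If all points are displaced by less than $\xi$, then so are all centers of mass, and every distance between a point and a center changes by less than $2\xi$. By induction, the run passes through the same clusterings.
\end{proof}

If distinct input points are desired, we can separate the anchor points slightly and halve $\xi$.

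\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Scale and translate the instance of Lemma~\ref{lem:embed} into $[0,1]^d$, where $d=12L+4$. It then tolerates displacements of length $\xi'=\Omega(\lambda^{-h/2})$. By Markov's inequality, the probability that the noise moves some point by $\xi'$ or more is at most
\[
nd\sigma^2/\xi'^2\le K'h\lambda^h\sigma^2
\]
for a constant $K'$ that depends only on $L$. Let $h$ be the largest integer for which the right-hand side is at most $1/2$. Then $n=O(h)=O(\log(1/\sigma))$ and $\lambda^h=\Omega(\sigma^{-2}/\log(1/\sigma))$. With probability at least $1/2$, the number of iterations is at least
\[
L^h=\bigl(\lambda^h\bigr)^{\ln L/\ln(420L)}.
\]
The exponent tends to $1$ as $L\to\infty$. Choose $L$ so that it exceeds $1-\gamma/2$. Then $L^h\ge\sigma^{-2+\gamma}$ for all sufficiently small $\sigma$.
\end{proof}

\section{Concluding Remarks}

We have determined the exponent of $1/\sigma$ in the smoothed complexity of $k$-means, but the right exponent of $n$ remains open. In our bound, one factor $n$ comes from the initial potential and one from the relation $\eta^2=n\eps$. The remaining factor $n^6$ arises because the union bound pays for up to three points per condition. A version of our argument with one condition per point would give $n^4$.

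The dimension in Theorem~\ref{thm:lower} grows as $\gamma$ tends to $0$. It would be interesting to know whether an exponent smaller than $2$ is possible when $d$ is fixed, in particular in the plane, or when the number of clusters is bounded.

\end{document}
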